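\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[The distance bound for once-stabilized splittings]{The optimal distance bound for mapping class groups of once-stabilized Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K30}
\keywords{Heegaard splitting, mapping class group, curve complex}

\begin{abstract}
We show that stabilizing a Heegaard splitting of genus $g\ge 3$ and distance at least four once produces a splitting with finitely presented mapping class group. The bound is optimal: for every $g\ge 3$ there is a splitting of distance three whose stabilization has a mapping class group that is not finitely generated. In genus two, distance five suffices.
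\end{abstract}

\maketitle

Let $M$ be a closed, connected, orientable 3-manifold. A \textit{Heegaard splitting} $(\Sigma,A,B)$ expresses $M$ as a union of two handlebodies $A$, $B$ that meet along their common boundary $\Sigma$. Its \textit{mapping class group} $Mod(M,\Sigma)$ is the group of isotopy classes of homeomorphisms of the pair $(M,\Sigma)$. The kernel of the natural map to $Mod(M)$ is the \textit{isotopy subgroup} $Isot(M,\Sigma)$. Hempel's \textit{distance} $d(\Sigma)$ is the least distance in the curve complex of $\Sigma$ between a curve that bounds a disk in $A$ and a curve that bounds a disk in $B$~\cite{hempel}.

Minsky~\cite{gordon} asked when $Mod(M,\Sigma)$ is finite, finitely generated or finitely presented. It is finite if $d(\Sigma)\ge 4$~\cite{meddist}, and it is finitely presented for reducible splittings of genus two~\cite{chokoda}. Iguchi's recent proof of Powell's conjecture~\cite{powell} gives finite generation for the splittings of $S^3$. Whether the group is always finitely generated is recorded as an open question in~\cite[Section 4]{elzenaar}.

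Suppose that $\Sigma$ is obtained by stabilizing a genus $g$ splitting $(\Sigma',A',B')$ once. Then $\Sigma$ can be regarded as a Heegaard surface in $A'$ or in $B'$, and the isotopies of $\Sigma$ inside these two handlebodies define subgroups $St^-$ and $St^+$ of $Isot(M,\Sigma)$. Johnson~\cite{johnson} proved that they generate $Isot(M,\Sigma)$ if $d(\Sigma')>2g+2$, and deduced from work of Scharlemann~\cite{schar:hbdy} that $Mod(M,\Sigma)$ is then finitely generated. Under the same hypothesis, Iguchi~\cite{iguchi} proved that $Isot(M,\Sigma)$ is an amalgam of the two subgroups and is finitely presented. We replace the bound by a constant:

\begin{Thm}
\label{mainthm}
Let $\Sigma'$ be a Heegaard surface of genus $g$ in $M$. Assume that $g\ge 3$ and $d(\Sigma')\ge 4$, or that $g=2$ and $d(\Sigma')\ge 5$. If $\Sigma$ is obtained by stabilizing $\Sigma'$ once, then
\[ Isot(M,\Sigma)=St^- *_{St^-\cap St^+} St^+ \]
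and $Mod(M,\Sigma)$ is finitely presented.
\end{Thm}

For $g\ge 3$ the bound cannot be lowered, even if one asks only for finite generation:

\begin{Thm}
\label{sharpthm}
For every $g\ge 3$ there is a closed hyperbolic 3-manifold $M$ with a genus $g$ Heegaard surface $\Sigma'$ such that $d(\Sigma')=3$ and, for the surface $\Sigma$ obtained by stabilizing $\Sigma'$ once, $Mod(M,\Sigma)$ is not finitely generated.
\end{Thm}

In particular, the general question of finite generation has a negative answer. We do not know whether five can be replaced by four when $g=2$.

The proofs in~\cite{johnson} and~\cite{iguchi} compare sweep-outs. We instead let the group act on a graph of stabilizing disks and study the graph by disk surgery, as Scharlemann~\cite{schar:gen2} and Cho~\cite{cho} did for the genus two splitting of $S^3$. For Theorem~\ref{sharpthm} we show that no finitely generated subgroup contains all the eyeglass twists~\cite{fs} of a certain pair of disks.

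Section~\ref{dualsect} reduces Theorem~\ref{mainthm} to the statement that the graph is a tree, and Section~\ref{wavesect} sets up the surgery. The main Lemma is proved in Sections~\ref{torussect} and~\ref{foursect}, and Theorem~\ref{mainthm} follows in Section~\ref{proofsect}. The examples are built in Section~\ref{examplesect}, and Theorem~\ref{sharpthm} is proved in Section~\ref{sharpsect}.

\section{Dual pairs}
\label{dualsect}

A \textit{meridian} of a handlebody $H$ is an essential simple closed curve in $\partial H$ that bounds a disk in $H$. If $x$ is a non-separating curve in a surface $S$, we write $S_x$ for the result of cutting along $x$ and capping off with two disks, called \textit{scars}. If $x$ is a meridian of $H$, we write $H_x$ for $H$ cut along the corresponding disk. Regular neighborhoods are denoted by $N(\cdot)$.

A \textit{dual pair} $(a,b)$ for $(\Sigma,A,B)$ consists of a meridian of $A$ and a meridian of $B$ that cross exactly once. It determines a destabilized splitting $(\Sigma',A',B')$, whose surface can be described either as $\Sigma_a$ or as $\Sigma_b$. Thus the destabilization is determined up to isotopy by $a$ alone, and also by $b$ alone. We identify $\Sigma_a$, $\Sigma_b$ and $\Sigma'$ by maps that are the identity outside $N(a\cup b)$. Then $A'=A_a$ and $B'=B_b$, and a meridian of $B$ that misses $a$ bounds a disk in $B'$.

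\begin{Def}
The graph $\mathcal T$ has a vertex for each isotopy class of meridians that occurs in a dual pair, and an edge for each dual pair.
\end{Def}

\begin{Lem}
\label{iftreelem}
If $d(\Sigma')\ge 4$ and $\mathcal T$ is a tree, then $Isot(M,\Sigma)$ is the amalgam of $St^-$ and $St^+$ over $St^-\cap St^+$, and this intersection is finitely generated.
\end{Lem}

\begin{proof}
Let $(a,b)$ be the pair created by the stabilization. Then $A$ is the union of $A'$ with a neighborhood of a boundary parallel arc in $B'$, and $a$ encircles the arc. The group $St^+$ is induced by the isotopies of $B'$ that return the arc to itself~\cite{schar:hbdy}, so it fixes $a$. The meridians dual to $a$ correspond to disks of parallelism for the arc. Any two of these are related by an isotopy of $B'$, since each can be shrunk to a small standard disk. So $St^+$ is transitive on the edges at $a$, and likewise $St^-$ is transitive on the edges at $b$. Together they generate a group that is transitive on the edges of $\mathcal T$.

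By~\cite[Theorem 1]{meddist}, the map $Mod(M,\Sigma')\to Mod(M)$ is injective when $d(\Sigma')\ge 4$. An element of $Isot(M,\Sigma)$ that fixes $a$ can be assumed to preserve $A'=A_a$. It is therefore isotopic to the identity through maps that preserve $\Sigma'$, so it lies in $St^+$. Similarly, the stabilizer of $b$ is $St^-$. If some element exchanged $A$ and $B$, then by transitivity some element would exchange $a$ and $b$. It would preserve $\Sigma'$ and exchange its sides, contrary to injectivity.

Thus $Isot(M,\Sigma)$ acts on $\mathcal T$ without inversions, with quotient a single edge, and Bass-Serre theory gives the amalgam. The edge group is generated by dragging the torus $N(a\cup b)$ around $\Sigma'$ and turning it through a half rotation. It is an extension of $\pi_1(\Sigma')$ by $\mathbb Z$.
\end{proof}

The next four sections are devoted to the following:

\begin{Lem}
\label{treelem}
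Under the hypotheses of Theorem~\ref{mainthm}, the graph $\mathcal T$ is a tree.
\end{Lem}

\section{Waves and cycles}
\label{wavesect}

Unless we say otherwise, curves are simple and essential, and curves that are discussed together are in pairwise minimal position with no triple points. A subsurface is \textit{essential} if its boundary curves are. The distance between two curves is bounded in terms of their intersection number. In a closed surface of genus at least two, it is at most two if they meet at most twice.

A curve $p\subset\partial H$ is \textit{close to} $H$ if it is disjoint from a meridian of $H$. This holds if $p$ meets a meridian $x$ once, since $\partial N(x\cup p)$ is then a meridian. The hypothesis $d(\Sigma')\ge 4$ says that
\begin{equation}
\label{fareq}
\text{no curve close to $A'$ is disjoint from a curve close to $B'$.}
\end{equation}

Let $x$ be a non-separating curve in $S$ and let $y$ be another curve. The arcs of $y\setminus x$ are the edges of a graph $\Gamma(y,x)\subset S_x$ whose vertices are the two scars. A \textit{cycle} is either one edge with both ends on the same scar, or two non-parallel edges that join the two scars. We make it a closed curve by adding chords in the scars. Two cycles with disjoint edges meet at most once in each scar that they share, and nowhere else.

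\begin{Lem}
\label{cyclelem}
Every cycle is essential in $S_x$.
\end{Lem}

\begin{proof}
If a cycle with two edges bounded a disk, the edges would be parallel. Suppose that a single edge, with both ends on one scar, cuts off a disk. By minimal position, the disk contains the other scar and every edge leaving that scar ends on the first. So the first scar has more endpoints than the second. But each has $|x\cap y|$ endpoints.
\end{proof}

Now let $x$ and $y$ be transverse, intersecting meridians of $H$. A \textit{wave} of $y$ on $x$ is an arc $\omega$ of $y\setminus x$, with both ends on the same side of $x$, whose union with an arc of $x$ bounds a disk in $H$. Outermost arcs of intersection in the disk bounded by $y$ show that there are at least two waves. The unions of $\omega$ with the two arcs of $x$ are the results of \textit{surgery} along $\omega$. Both bound disks in $H$. After a small isotopy, both miss $x$ and meet $y$ fewer times than $x$ does. If $x$ is non-separating and the curves are in minimal position, Lemma~\ref{cyclelem} shows that $\omega$ closes up to a meridian $\hat\omega$ of $H_x$.

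Let $R\subset\partial H$ be a connected essential subsurface. A meridian \textit{spans} $R$ if it meets $R$ in a single arc and this arc is essential in $R$.

\begin{Lem}
\label{spanlem}
Assume that $R$ contains no meridian and that some meridian spans $R$. Let $y$ be a meridian that meets $R$ in at least two arcs, all essential in $R$. Among the meridians that span $R$, choose $v$ to meet $y$ as few times as possible. Then every wave of $y$ on $v$ contains a component of $y\setminus R$. In particular, at least two components of $y\setminus R$ miss $v$.
\end{Lem}

\begin{proof}
Suppose that a wave $\omega$ contains no such component. We show that one of the two surgered curves spans $R$, which contradicts the choice of $v$.

The wave crosses $\partial R$ at most twice. If it does so twice, then its ends are outside $R$ and it contains one arc of $y\cap R$, so we take the surgered curve that avoids $v\cap R$. If it does so once, each surgered curve meets $R$ in one arc, and these arcs cannot both be inessential. If $\omega$ misses $R$, we take the curve that contains $v\cap R$. If $\omega\subset R$, one surgered curve lies in $R$ and is therefore trivial, so the other spans $R$.
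\end{proof}

Let $(a,b)$ be a dual pair and let $c$ be a meridian of both $A$ and $B$. A wave of $c$ on $a$, taken in $A$, is \textit{short} for $(a,b)$ if it meets $b$ at most once. Short waves on $b$ are defined symmetrically. The main Lemma is:

\begin{Lem}
\label{shortlem}
Assume that the destabilization at $(a,b)$ satisfies the hypotheses of Theorem~\ref{mainthm}. If $c$ is a meridian of both $A$ and $B$ other than $\partial N(a\cup b)$, then $c$ has a short wave on $a$ or on $b$.
\end{Lem}

This will imply that $\mathcal T$ is connected. The next Lemma will rule out circuits.

\begin{Lem}
\label{uniquelem}
Let $(a,b)$ and $(a,b_1)$ be distinct dual pairs whose destabilization has distance at least four. Then $c$ cannot have both a wave $\alpha$ on $a$ that is short for $(a,b)$ and a wave $\alpha_1$ on $a$ that is short for $(a,b_1)$.
\end{Lem}

\begin{proof}
We first find a meridian $m=m^0\cup m^1$ of $B'$ in $\Sigma_a$. If $b_1$ meets $b$, let $m^1$ be a wave of $b_1$ on $b$ that misses $a$, and let $m^0$ be the arc of $b$ between its ends that misses $a$. Otherwise let $m$ be the band sum of $b$ and $b_1$ along $a$, which is essential because $b$ and $b_1$ are not parallel. In this case put $m^1=b_1\setminus a$, so that $m^0$ consists of $b\setminus a$ and a chord in each scar.

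Suppose that $\alpha$ and $\alpha_1$ exist. The meridians $x=\hat\alpha$ and $x_1=\hat\alpha_1$ of $A'$ cross at most once. Since their algebraic intersection number is zero, they can be taken to be disjoint. We have $|x\cap m^0|\le 2$ and $|x_1\cap m^1|\le 1$. Removing innermost bigons between $x\cup x_1$ and $m$ only deletes intersection points, so we may assume minimal position.

If $|x\cap m|\ge 5$, some arc of $x\setminus m$ has both ends on $m^1$. Closing it up along $m^1$ gives an essential curve that meets each of $m$ and $x_1$ at most once, contrary to~\eqref{fareq}. If $|x\cap m|$ is three or four, close up any arc of $x\setminus m$ along an arc of $m$ containing at most one other point of $x$. The result meets $m$ at most once and $x$ at most twice, so $d(\Sigma')\le 3$. If $|x\cap m|\le 2$ then $d(\Sigma')\le 2$. Each case is a contradiction.
\end{proof}

\section{Spanning a torus}
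\label{torussect}

In this section and the next we prove Lemma~\ref{shortlem}. Suppose for a contradiction that $c$ has no short wave. If $c$ missed $a\cup b$, it would be a meridian of both $A'$ and $B'$. If it met only one of $a$, $b$, every wave would be short. So $c$ has a wave $\alpha$ on $a$ and a wave $\beta$ on $b$, and $\beta$ meets $a$ at least twice.

\begin{Lem}
\label{toruslem}
After possibly exchanging the roles of $A$ and $B$, there is a one-holed torus $T\subset\Sigma$ containing $a$ with the following properties.
\begin{enumerate}
\item[(i)] No meridian of $B$ lies in $T$, and every essential arc in $T$ extends to a meridian of $B$ that spans $T$.
\item[(ii)] The curves $c$ and $\partial T$ are in minimal position, and $\alpha\setminus T$ is a component of $c\setminus T$. The arcs of $c\cap T$ just before and after it have non-zero algebraic intersection numbers with $a$, of opposite signs.
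\end{enumerate}
\end{Lem}

\begin{proof}
Every cycle of $\Gamma(c,a)$ meets $\hat\alpha$ at most once, so it is close to $A'$. Likewise every cycle of $\Gamma(c,b)$ is close to $B'$. Suppose that $\Gamma(c,a)$ has a cycle whose edges miss $b$, and that $\Gamma(c,b)$ has a cycle whose edges miss $a$. Close up the first alongside $a\setminus b$ and the second alongside $b\setminus a$. The resulting curves miss $a\cup b$ and each other, contrary to~\eqref{fareq}. By symmetry, we may therefore assume that the edges of $\Gamma(c,a)$ that miss $b$ are all parallel and join the two scars.

The wave $\beta$ meets $a$ in $n\ge 2$ points. It contains $n-1$ of these edges, so it always crosses $a$ in the same direction. Let $b^*$ be the result of surgery along $\beta$ that uses the arc of $b$ missing $a$. It is disjoint from $b$ and has algebraic intersection number $\pm n$ with $a$. Let $K$ be the smallest rectangle containing the $n-1$ edges (a single edge if $n=2$), and put $T=N(a\cup K)$.

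If $b$ met $K$, it would run inside $K$, and both $b$ and $b^*$ would lie in $T$. This is impossible, because disjoint non-separating curves in a one-holed torus are parallel. So $b$ misses $K$, and each of $b$, $b^*$ meets $T$ in one arc. The two arcs are disjoint, essential and not parallel, so they cut $T$ into a disk. Hence a neighborhood in $B$ of $T$ and the disks bounded by $b$, $b^*$ is a product $T\times[0,1]$, with $T=T\times\{1\}$, that meets the rest of $B$ in a disk in $T\times\{0\}$. Every vertical disk in the product can be isotoped off this disk. This proves (i).

Now enlarge $K$ to contain all the edges of $\Gamma(c,a)$ that are parallel to it. This changes $T$ by an isotopy. Each arc of $c\cap T$ crosses $a$ at least once, always in the same direction. Each arc of $c\setminus T$ closes up to a cycle, either alone or with an edge in $K$. So all these arcs are essential. Since $\alpha$ has both ends on the same side of $a$, (ii) follows.
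\end{proof}

Compressing $T$ along $a$ gives a disk $\Delta\subset\Sigma'$. We call the components of $c\setminus T$ \textit{outer arcs}, and we keep the name $\alpha$ for $\alpha\setminus T$. Adding a straight chord of $\Delta$ to an outer arc $f$ gives a curve $\hat f$. This curve is a cycle, so it is close to $A'$.

Apply Lemma~\ref{spanlem} to $T$ and $c$ to obtain a meridian $v$ of $B$. Since any curve can be put in minimal position with $c$ and $\partial T$ at the same time, $v$ is in minimal position with $c$. Let $\hat v\subset\Sigma'$ be the arc $v\setminus T$ closed up by a chord, and let $z\subset T$ be the non-separating curve that misses $v$. Put $S=\Sigma_v$ and $H=B_v$.

By (i), some meridian of $B$ meets $z$ once. Surgery on it along a wave of $v$ gives two curves, one of which again meets $z$ once. By induction, there is a meridian $u$ of $H$ that meets $z$ once. Thus $\partial N(u\cup z)$ is a meridian of $H$ that misses $z$.

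The surface $U=N(T\cup v)$ is a two-holed torus. Let $W$ be its complement. Then $S=W\cup U_v$ and $\Sigma'=W\cup U_a$, where $U_v$ and $U_a$ are annuli with cores $z$ and $\hat v$. So the identity on $W$ extends to a homeomorphism $\phi:S\to\Sigma'$ taking $z$ to $\hat v$. A meridian of $H$ that misses $z$ can be isotoped into $W$, where it misses $a$ and bounds a disk in $B$. Therefore
\begin{equation}
\label{phieq}
\text{$\phi$ takes meridians of $H$ that miss $z$ to meridians of $B'$.}
\end{equation}
In particular, $\hat v$ is close to $B'$.

If $\alpha$ missed $v$, then $\hat v$ would meet $\hat\alpha$ at most once and so be close to $A'$ as well. Thus $c$ meets $v$, and we fix a wave $\gamma$ of $c$ on $v$. By Lemma~\ref{spanlem}, $\gamma$ contains an outer arc $f$. The curves $\hat f$ and $\hat v$ meet at most once, so $d(\Sigma')\le 1+2+1$. This proves Lemma~\ref{shortlem} when $d(\Sigma')\ge 5$.

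\section{Distance four}
\label{foursect}

We keep the notation of Section~\ref{torussect} and assume that $g\ge 3$. Let $\partial^+$ and $\partial^-$ be the two arcs of $\partial T\setminus v$. Each runs from one end of $v\cap T$, which we call the left, to the other, which we call the right. Two arcs from $\partial^+$ to $\partial^-$ outside $T$ are \textit{parallel} if they bound a rectangle together with subarcs of $\partial^+$ and $\partial^-$. Since $\Sigma$ is orientable, parallel arcs have the same left to right order at both ends.

\begin{Lem}
\label{twoclasslem}
The outer arcs that miss $v$ all run from $\partial^+$ to $\partial^-$, and they fall into at most two parallel classes. If there are two classes, then on each of $\partial^+$ and $\partial^-$ they are separated by an end of $\alpha$.
\end{Lem}

\begin{proof}
If such an arc $f$ had both ends on the same side, $\hat f$ would miss $\hat v$, contrary to~\eqref{fareq}. Given two non-parallel arcs, join their ends on $\partial^+$ by a chord of $\Delta$, and do the same on $\partial^-$. The resulting curve is essential and misses $\hat v$, so it is not close to $A'$. Hence both chords cross the chord of $\hat\alpha$, and there is an end of $\alpha$ between the two arcs on each side. This cannot happen for all three pairs among three arcs.
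\end{proof}

Let $w$ be the union of $\gamma$ with an arc of $v$ that meets $\partial T$ at most once, pushed off $v$. It is a meridian of $H$, and it meets $W$ in the outer arcs of $\gamma$ and at most one other arc. Let $P\subset S$ be the union of the annulus $U_v$, one band for each parallel class of outer arcs in $\gamma$, and any complementary disks. Then $P$ is an essential one- or two-holed torus containing $z$, and $|w\cap\partial P|\le 2$.

For an outer arc $f\subset\gamma$, let $f^*\subset P$ be a curve formed by $f$ and an arc across $U_v$. We can choose $\phi$ to take $f^*$ to $\hat f$. So \eqref{fareq} and~\eqref{phieq} imply that
\begin{equation}
\label{goaleq}
\parbox{0.8\textwidth}{no curve in $S$ is disjoint both from some $f^*$ and from a meridian of $H$ that misses $z$.}
\end{equation}
Since $\chi(S)\le -4$, it follows that
\begin{equation}
\label{smalleq}
\parbox{0.8\textwidth}{no connected subsurface that contains $P$ and has $\chi\ge -3$ contains a meridian of $H$ that misses $z$.}
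\end{equation}
This has two consequences. First, $w$ cannot be isotoped to meet $z$ fewer than two times, since $N(P\cup w)$ would then contain such a meridian. Second, no essential subsurface $R$ with $z\subset R\subset P$ and $\chi(R)\ge -1$ contains a meridian, since a component of $\partial R$ would then be one.

Suppose for the moment that $P$ is two-holed. An arc of $\gamma\cap T$ between two outer arcs of $\gamma$ either crosses $z$ once or is parallel to $v\cap T$. In the second case its ends are both on $\partial^+$ or both on $\partial^-$, and we call it a \textit{turn}. An arc of $w\setminus z$ is \textit{regular} if it consists of outer arcs of $\gamma$ joined by turns, extended at each end to $z$. All but at most one of the arcs of $w\setminus z$ are regular.

A turn between two arcs of the same class goes once around the annulus $U_v$. So a regular arc runs through $P\setminus z$ without backtracking and cannot form a bigon with $z$. Removing a bigon therefore only merges the exceptional arc with its two neighbors. We may thus assume that $w$ is in minimal position with $z$, and that all but at most one of its arcs are still regular.

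\begin{Lem}
\label{arclem}
Suppose that $P$ is two-holed and that $f'$ is a regular arc with ends on opposite sides of $z$. Let $\kappa\subset P$ be the arc that joins the two components of $\partial P$ and misses $z\cup f'$. Then there is an arc $\kappa'\subset P$ that joins the two components of $\partial P$ and misses both $\kappa$ and some $f^*$.
\end{Lem}

\begin{proof}
The arc $f'$ contains $2k+1$ outer arcs, with $k$ turns on each side. If $k=0$, let $\kappa'$ be a parallel copy of $\kappa$. Assume that $k\ge 1$. Number the ends of these outer arcs on $\partial^+$ from left to right, and do the same on $\partial^-$. The turns are nested, and $w$ crosses $z$ at the ends of $f'$. So on each side the turns join end $i$ to end $2k+2-i$ for $i\le k$.

Let the two classes occur $m_1>m_2$ times in $f'$. Exchanging left and right if necessary, assume that the first class is on the left in $\partial^+$. Suppose that $m_2=0$, or that the first class is also on the left in $\partial^-$. Then the leftmost and rightmost outer arcs form a closed loop with two of the turns, which is impossible. So both classes occur, and the first is on the right in $\partial^-$.

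Suppose that $m_1\ge k+2$. By Lemma~\ref{twoclasslem}, one end of $\alpha$ lies to the right of end $k+2$ in $\partial^+$, and the other lies to the left of end $k$ in $\partial^-$. The two turns with $i=k$ bound a rectangle in $T$ around $v\cap T$, and the ends of $\alpha$ lie at opposite ends of this rectangle. So $c$ runs through the rectangle in the same direction just before and just after $\alpha$. This contradicts Lemma~\ref{toruslem}(ii).

Thus $m_1=k+1$ and $m_2=k$, and every turn of $f'$ joins arcs of different classes. Let $t\subset P\setminus z$ be the curve made of one arc of each class and one turn on each side, and let $f$ be an arc of the first class. Then $t$ meets $f^*$ once. The arc $f'$ follows $f$ and winds $k$ times around $t$, so it is the image of $f^*\setminus z$ under a power $\tau$ of the Dehn twist about $t$.

The surface $P$ is a regular neighborhood of the chain $z\cup f^*\cup t$. Picture it as a flat torus with two holes at the same height, where $f^*$ is horizontal and $z$, $t$ are vertical circles that separate the holes. The horizontal circle through the holes consists of an arc $\kappa_0$ missing $z$ and an arc $\kappa'$ missing $t$. Both miss $f^*$. Since $\kappa=\tau(\kappa_0)$ and $\tau(\kappa')=\kappa'$, the arc $\kappa'$ misses $\kappa$.
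\end{proof}

\begin{Lem}
\label{Zlem}
There are an essential subsurface $R$, with $z\subset R\subset P$ and $\chi(R)=-1$, and a meridian $w_1$ of $H$ that spans $R$, such that $|w_1\cap\partial P|\le 2$ and $Z=N(R\cup w_1)$ contains a curve $y$ disjoint from some $f^*$.
\end{Lem}

\begin{proof}
If $P$ is one-holed, take $R=P$, $w_1=w$ and $y=\partial P$. Assume that $P$ is two-holed. Apply Lemma~\ref{spanlem} to the annulus $N(z)$ and the meridian $w$. We get a meridian that meets $z$ once and misses two arcs of $w\setminus z$. One of these arcs, $f'$, is regular. Put $R=N(z\cup f')$, which is spanned by this meridian.

If the ends of $f'$ are on opposite sides of $z$, then $R$ is a one-holed torus. Otherwise $f'$ cuts off one boundary component of the four-holed sphere $P\setminus z$. By Lemma~\ref{cyclelem} this component is not a copy of $z$. So $R$ is a pair of pants with a boundary curve parallel into $\partial P$.

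Put $w$ in minimal position with $\partial R$ and $\partial P$. If $w$ spans $R$, let $w_1=w$. Otherwise Lemma~\ref{spanlem} gives a meridian $w_1$ that spans $R$ and misses two arcs of $w\setminus R$. One of these arcs, $h$, lies in $P$. The subsurface $N(R\cup h)$ is essential and has the same Euler characteristic as $P$, so its complement in $P$ consists of annuli. Since $w_1$ meets it in one arc, we can arrange that $|w_1\cap\partial P|\le 2$.

If $R$ is a pair of pants, or if $w_1$ is isotopic into $P$, then $Z$ contains a curve parallel into $\partial P$, and we take this for $y$. In the remaining case, let $\kappa$ and $\kappa'$ be as in Lemma~\ref{arclem}. Then $R$ is $P$ cut along $\kappa$, and $Z$ is the union of $R$ with a band along the essential arc $e=w_1\setminus P$. Close up $e$ along arcs of $\partial P\setminus\kappa$, using $\kappa'$ if its ends lie on different components of $\partial P$. The result is an essential curve in $Z$ that misses $f^*$.
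\end{proof}

\begin{proof}[Proof of Lemma~\ref{shortlem}]
Let $R$, $w_1$, $Z$ and $y$ be as in Lemma~\ref{Zlem}. As $R$ contains no meridian, $Z$ is essential and $\chi(Z)=-2$. Compressing $Z$ along $w_1$ gives a copy of $R$ cut along an essential arc, which consists of one or two annuli. Push their interiors into $H$. They are incompressible, since by~\eqref{smalleq} no component of $\partial Z$ is a meridian. They are not all boundary parallel, since $\chi(S)<\chi(Z)$. Let $F$ be the union of those that are not, and let $Z'$ be the union of $Z$ with the annuli in $S$ to which the others are parallel. Then $\partial F=\partial Z'$.

There is a meridian $\mu$ of $H$ that misses $z\cup\partial F$. To see this, choose a meridian disk that misses $z$ and meets $F$ in as few components as possible. Cutting and pasting removes circles and arcs that are inessential in $F$. If any intersection remains, an outermost arc gives a boundary compression of a component of $F$, disjoint from $z$. The result of that compression is an essential disk that misses $z$ and $F$.

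The subsurface $P\cup Z'$ is obtained from $N(P\cup w_1)$ by adding disks and annuli, so it has $\chi\ge -3$. By~\eqref{smalleq}, $\mu$ does not lie in $Z'$. So $\mu$ misses $Z'$, and hence $y$. This contradicts~\eqref{goaleq}.
\end{proof}

\section{The Proof of Theorem~\ref{mainthm}}
\label{proofsect}

\begin{proof}[Proof of Lemma~\ref{treelem}]
Let $(a',b')$ be any dual pair and put $c=\partial N(a'\cup b')$. This curve determines the pair, since it bounds only one one-holed torus, and this torus contains only one non-separating meridian of each handlebody.

Let $(a,b)$ be a different pair whose destabilization is isotopic to $\Sigma'$. By Lemma~\ref{shortlem}, $c$ has a short wave, say $\alpha$ on $a$. The two results of surgery along $\alpha$ meet $b$ in $|\alpha\cap b|$ and $|\alpha\cap b|+1$ points, so one of them is dual to $b$. This gives an adjacent edge of $\mathcal T$, with the same destabilization, that has fewer intersections with $c$. By induction we reach $(a',b')$. Thus $\mathcal T$ is connected, and every dual pair destabilizes to $\Sigma'$.

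Suppose that $\mathcal T$ contains an embedded circuit with $k$ edges, and let $(a',b')$ be one of them. Put $c$ and all the curves of the circuit in minimal position. To each of the other $k-1$ edges, assign an endpoint on which $c$ has a wave that is short for that edge. The vertices $a'$ and $b'$ are never assigned, because they miss $c$. So one of the other $k-2$ vertices is assigned twice, contrary to Lemma~\ref{uniquelem}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Lemmas~\ref{iftreelem} and~\ref{treelem} express $Isot(M,\Sigma)$ as an amalgam of $St^-$ and $St^+$ over a finitely generated group. Each of $St^\pm$ is isomorphic to the isotopy subgroup of the genus $g+1$ splitting of a genus $g$ handlebody~\cite[Section 1]{johnson}. This group is finitely presented for $g\ge 2$ by~\cite[Theorem 1.3]{iguchi}. So $Isot(M,\Sigma)$ is finitely presented. Since $d(\Sigma')\ge 3$, the manifold $M$ is hyperbolic by~\cite{hempel} and geometrization. Hence $Mod(M)$ is finite, and $Isot(M,\Sigma)$ has finite index in $Mod(M,\Sigma)$.
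\end{proof}

\section{Splittings of distance three}
\label{examplesect}

The examples are built from sufficiently generic handlebodies, in the spirit of~\cite{ijk}. To control their meridians we use a variant of the bounded projection theorems of Li~\cite{li} and Masur-Schleimer~\cite{ms}.

\begin{Lem}
\label{genericlem}
Let $x$ and $z$ be non-separating curves in a closed surface $S$ that do not lie together in a connected subsurface with $\chi\ge -2$. Fix a cycle $q$ of $\Gamma(z,x)$. There is a constant $C$ with the following property. Let $H$ be a handlebody bounded by $S$, with $x$ as a meridian, such that every meridian of $H_x$ is at distance greater than $C$ from $q$. Let $m$ be any meridian of $H$. Then $\Gamma(m,z)$ has at least three edges, and whichever one is deleted, the remaining edges that miss $x$ include two that are not parallel.
\end{Lem}

\begin{proof}
Put $n=|x\cap z|\ge 3$, and suppose that the conclusion fails for $m$.

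First suppose that $m$ misses $x$ and is inessential in $S_x$. Then $m$ is parallel to $x$ or bounds a one-holed torus containing $x$, and in either case it meets $z$. All but one of the edges of $\Gamma(m,z)$ are parallel, so $m\cup z$ lies in a connected subsurface with $\chi\ge -2$. In the second case, $z$ cuts the torus into disks and annuli, so we can add the torus without lowering $\chi$. This contradicts the hypothesis on $x$ and $z$.

Otherwise, if $m$ meets $x$, let $\omega$ be a wave of $m$ on $x$ that does not contain the deleted edge. If $m$ misses $x$, put $\omega=\hat\omega=m$. In both cases $\hat\omega$ is a meridian of $H_x$. If $|\omega\cap z|\le n$, then $\hat\omega$ meets $q$ at most $n+1$ times.

Suppose that $|\omega\cap z|>n$. The undeleted edges in $\omega$ are parallel, so $\omega$ always crosses $z$ in the same direction. Let $T$ be a neighborhood of $z$ and the smallest rectangle containing these edges. It is a one-holed torus that meets $x$ in essential arcs, and $\omega\cap T$ is connected. Since $\omega$ crosses some arc of $z\setminus x$ twice in the same direction, the component of $T\setminus x$ containing $\omega\cap T$ is not a disk. So it is an annulus. Its core is non-separating, misses $x$ and is not parallel to $x$, so it is essential in $S_x$. The core can be made to meet $q$ at most $n$ times, and it can be made to meet $\hat\omega$ at most once.

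In every case the distance from $\hat\omega$ to $q$ is bounded in terms of $n$. Let $C$ be this bound.
\end{proof}

Fix $g\ge 3$. Write a closed surface $\Sigma'$ of genus $g$ as the union of a disk and two subsurfaces $Y_1$, $Y_2$ that meet in a square $Q$. We require that each $Y_i$ have positive genus and two boundary components, and that $Q$ be a neighborhood in $Y_i$ of an arc $\lambda_i$ joining these components. (Start with two annuli that cross once in a torus, and add $g-1$ handles, at least one to each annulus.)

Choose a non-separating curve $D'$ in $Y_1$ whose distance from $\lambda_1$ in the arc and curve complex of $Y_1$ is at least five. Choose $E'\subset Y_2$ in the same way. Note that $E'\cap Y_1$ consists of copies of $\lambda_1$.

\begin{Lem}
\label{filllem}
There is no curve $y\subset\Sigma'$ that, for each of $D'$ and $E'$, either misses that curve or lies with it in a one-holed torus.
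\end{Lem}

\begin{proof}
Suppose that $y$ exists. By symmetry, assume that it cannot be isotoped off $Y_1$. There is a path $D',y_1,y,y_2,E'$ in the curve complex, where each $y_i$ is either $y$ or the boundary of a one-holed torus containing $y$. Such a torus neither contains $Y_1$ nor misses it, so every curve in the path meets $Y_1$ essentially. Intersecting with $Y_1$ gives a path of length at most four from $D'$ to $\lambda_1$, a contradiction.
\end{proof}

Let $\Sigma$ be the result of replacing $Q$ by a one-holed torus containing curves $a$ and $b$ that cross once. Replace each arc of $D'\cap Q$ by an arc that misses $a$ and crosses $b$ once. Replace each arc of $E'\cap Q$ by an arc that misses $b$ and crosses $a$ once. All these arcs can be chosen to be disjoint. We obtain disjoint curves $D,E\subset\Sigma$ with $D=D'$ in $\Sigma_a$ and $E=E'$ in $\Sigma_b$. None of $a\cup D$, $b\cup E$, $D\cup E$ separates $\Sigma$.

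Let $A$ be a handlebody with meridians $a$ and $D$, and let $B$ be a handlebody with meridians $b$ and $E$. They are determined by the choice of the genus $g-1$ handlebodies $A_{a,D}$ and $B_{b,E}$. Put $M=A\cup_\Sigma B$. Then $(\Sigma,A,B)$ is the stabilization of a splitting $(\Sigma',A',B')$.

We will apply Lemma~\ref{genericlem} with $(H,x,z)$ equal to each of
\[ (A',D',E'),\qquad (A_D,a,E),\qquad (B',E',D'),\qquad (B_E,b,D). \]
The curves $D'$ and $E'$ fill $\Sigma'$ by Lemma~\ref{filllem}, so they satisfy its hypothesis. The curve $b$ crosses a copy of $Y_1$ in $\Sigma$ once, along $\lambda_1$. So $b$ and $D$ fill the union of this copy with a band, which is an essential subsurface of $\Sigma_E$ with $\chi=\chi(Y_1)-1\le -3$. The same applies to $a$ and $E$.

In the four cases, $H_x$ is $A_{a,D}$ or $B_{b,E}$. There are curves arbitrarily far from the meridians of a handlebody of genus at least two~\cite{hempel}. We can therefore choose $A_{a,D}$ and $B_{b,E}$ so that Lemma~\ref{genericlem} applies in all four cases, with $C\ge 6$.

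\begin{Lem}
\label{threelem}
With these choices, $d(\Sigma')\ge 3$.
\end{Lem}

\begin{proof}
Suppose that a curve $y$ misses a meridian $m$ of $A'$ and a meridian $m'$ of $B'$. By Lemma~\ref{filllem} and symmetry, we may assume that $y$ meets $D'$ and does not lie with it in a one-holed torus. Then $\Gamma(y,D')$ has a cycle $p$. Moreover, $m$ is neither $D'$ nor the boundary of a one-holed torus containing $D'$. So $m$, or a wave of $m$ on $D'$, gives a meridian of $A'_{D'}$ that meets $p$ at most once.

By Lemma~\ref{genericlem} for $B'$, the graph $\Gamma(m',D')$ has a cycle whose edges miss $E'$. It meets each of $p$ and the fixed cycle $q$ of $\Gamma(E',D')$ at most twice. Thus a meridian of $A'_{D'}$ is within distance six of $q$, contrary to our choice.
\end{proof}

Let $F=\Sigma_{D,E}$, a closed surface of genus $g-1\ge 2$. Collapse its four scars to marked points, and let $X$ be their complement. Let $\xi$ be one of the points coming from $D$, and let $\eta$ be one of those coming from $E$. Write $\mathcal C_\xi$ and $\mathcal C_\eta$ for the curve complexes of $F\setminus\xi$ and $F\setminus\eta$.

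\begin{Lem}
\label{boundedlem}
There is a bounded subset of $\mathcal C_\xi$ with the following property. If $c$ is a meridian of both $A$ and $B$ that bounds a one-holed torus, then one or two arcs of $c\cap X$ form a closed curve in $F$ which, when pushed off $\xi$, lies in this subset. The same holds for $\eta$.
\end{Lem}

\begin{proof}
By Lemma~\ref{genericlem}, every meridian of $A_D$ meets $E$ at least three times and does not lie with $E$ in a one-holed torus. The same holds for $B_E$ and $D$. If $c$ missed $D\cup E$, it would be a meridian of $A_D$ or of $B_E$, since its torus cannot contain both $D$ and $E$. If $c$ met just one of $D$, $E$, then a wave would give a meridian of $A_D$ or $B_E$ missing the other. So $c$ has a wave $\alpha$ on $D$ and a wave $\beta$ on $E$.

We claim that no arc of $c\cap X$ forms a bigon with $D$ in $\Sigma_E$. Such a bigon would contain a scar of $E$. If it contains just one, then every arc of $c\cap X$ that leaves this scar ends on $D$, so $\alpha$ crosses $E$ at most twice. If it contains both, then $\alpha$ is confined to the bigon and the handle at $E$, so $\hat\alpha$ lies with $E$ in a one-holed torus. Both are impossible.

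All but one of the arcs of $\hat\beta\setminus D$ in $\Sigma_E$ are arcs of $c\cap X$. By the claim, removing a bigon between $\hat\beta$ and $D$ only merges the exceptional arc with its neighbors. So the same is true in minimal position. Apply Lemma~\ref{genericlem} to $(B_E,b,D)$ and delete the exceptional arc. We find arcs of $c\cap X$ that form a cycle of $\Gamma(\hat\beta,D)$ and can be isotoped off $b$ in $\Sigma_E\setminus D$. This cycle meets a fixed cycle of $\Gamma(b,D)$ only at the two marked points coming from $D$. So the two cycles determine curves a bounded distance apart in $\mathcal C_\xi$.
\end{proof}

\section{The Proof of Theorem~\ref{sharpthm}}
\label{sharpsect}

Following an idea of Leininger, Mj and Schleimer~\cite{lms}, we use curves to locate a marked point in the universal cover $\tilde F$. Fix a lift $\tilde\xi$ of $\xi$, and let $S^1_\infty$ be the circle at infinity of $\tilde F$. For $u\in\mathcal C_\xi$, let $\Lambda(u)\subset S^1_\infty$ be the limit set of the subgroup of $\pi_1(F,\xi)$ carried by the component of $F\setminus u$ that contains $\xi$.

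\begin{Lem}
\label{limitlem}
As $u$ ranges over a bounded subset of $\mathcal C_\xi$, the sets $\Lambda(u)$ all miss some open interval of $S^1_\infty$.
\end{Lem}

\begin{proof}
Fix a hyperbolic metric on $F$ and a closed geodesic $\delta$ that cuts $F$ into disks. Let $\tilde\delta$ be a lift. We claim that the nearest point projections of the sets $\Lambda(u)$ to $\tilde\delta$ have uniformly bounded diameter. If not, then after translating along $\tilde\delta$ we find geodesics that converge to $\tilde\delta$, the $n$th of which crosses no lift of some simple closed geodesic $u_n$. A Hausdorff limit of the $u_n$ is then a geodesic lamination that $\delta$ does not cross. This is impossible, because $\delta$ is not simple and its complementary regions are disks.

If $u$ and $u'$ are disjoint, the component of $F\setminus(u\cup u')$ containing $\xi$ carries a non-trivial element of $\pi_1(F,\xi)$. So $\Lambda(u)$ meets $\Lambda(u')$. Hence the union of the $\Lambda(u)$ over a bounded set has bounded projection, and it misses a neighborhood of an endpoint of $\tilde\delta$.
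\end{proof}

Given an embedded arc in $X$ from $\xi$ to $\eta$, let $k\subset\Sigma$ be the band sum of $D$ and $E$ along it. The corresponding \textit{eyeglass twist}~\cite{fs} is the product of Dehn twists $e=\tau_k\tau_D^{-1}\tau_E^{-1}$. It extends over $A$, where $D$ bounds a disk and $k\cup E$ bounds an annulus. It extends over $B$ for the symmetric reason. On $X$ it induces the Dehn twist $\bar e$ about the boundary of a disk containing the arc.

\begin{proof}[Proof of Theorem~\ref{sharpthm}]
Let $G\subset Mod(M,\Sigma)$ be the finite index subgroup that preserves $A$, $B$ and the orientation. Suppose that $G$ is finitely generated, and fix a finite symmetric generating set.

We first project $G$ to the pure mapping class group of $X$, as in~\cite{mm}. Let $\mu$ be a finite set of curves that fills $\Sigma$ and includes $\partial N(a\cup b)$. For $h\in G$, let $\pi(h)$ be the set of isotopy classes of the arcs and curves in which the members of $h(\mu)$ meet $X$. This system fills $X$, so its stabilizer is finite. Its size and its internal intersection numbers are bounded independently of $h$, so these systems fall into finitely many orbits. Fix a representative of each orbit. Call a pure mapping class $\psi$ of $X$ \textit{adapted} to $h$ if $\psi^{-1}\pi(h)$ is one of the representatives.

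If $s$ is a generator, the intersection numbers between $\pi(h)$ and $\pi(hs)$ are uniformly bounded. Thus if $\psi$ is adapted to $h$ and $\psi'$ is adapted to $hs$, then $\psi^{-1}\psi'$ lies in a fixed finite set. Choose a point $o$ in the Teichm\"uller space of $X$, and a compact path connected set $K$ that contains $o$ and its images under this finite set. Let $\mathcal U$ be the union of the sets $\psi K$ over all adapted $\psi$.

Let $\psi_0$ be adapted to the identity and put $\sigma_0=\psi_0 o$. For any eyeglass twist $e$, the class $\bar e\psi_0$ is adapted to $e$. Writing $e$ as a word in the generators, we see that
\begin{equation}
\label{patheq}
\text{$\sigma_0$ and $\bar e\sigma_0$ are joined by a path in $\mathcal U$.}
\end{equation}

Next we locate $\xi$ and $\eta$ along such paths. Filling in the punctures of a point $\sigma$ of Teichm\"uller space and uniformizing gives a marked hyperbolic structure on $F$. Fix a curve $u_0\in\mathcal C_\xi$. If $\psi$ is adapted to $h$, then the curve that Lemma~\ref{boundedlem} provides for $h(\partial N(a\cup b))$ is made of arcs of $\pi(h)$. It is therefore the image under $\psi$ of one of finitely many curves. So $\psi(u_0)$ lies in a bounded subset of $\mathcal C_\xi$ that does not depend on $h$.

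For $\sigma\in\psi K$, let $u$ be the $\sigma$-geodesic in $F$ homotopic to $\psi(u_0)$, pushed off $\xi$ if necessary. Since $K$ is compact, $u$ is a uniformly bounded distance from $\psi(u_0)$ in $\mathcal C_\xi$. Moreover, $\tilde\xi$ lies in the convex hull of $\Lambda(u)$ with respect to $\sigma$. By Lemma~\ref{limitlem}, there is an open interval $I\subset S^1_\infty$ such that $\tilde\xi$ lies in the convex hull of $S^1_\infty\setminus I$ for every $\sigma\in\mathcal U$.

In the same way we obtain an interval $J$ for a lift $\tilde\eta$ of $\eta$. Choose a deck transformation that takes $S^1_\infty\setminus J$ into $I$, and replace $\tilde\eta$ by its image. For each $\sigma$, identify $\tilde F$ isometrically with the Poincar\'e disk, sending the ends of $I$ to $\pm 1$ and a fixed point of $I$ to $i$. Then $\tilde\eta-\tilde\xi$ is a non-zero complex number that depends continuously on $\sigma$. It has positive imaginary part for every $\sigma\in\mathcal U$.

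Every homotopy class of paths from $\xi$ to $\eta$ in $F$ contains an embedded arc in $X$, as one sees by pushing $\xi$ around loops. Choose an arc that lifts to a path from $\tilde\xi$ to $\tilde\eta$, and let $e$ be its eyeglass twist. On $F$, the map $\bar e$ is isotopic to the identity by a rotation of a disk around the arc. This isotopy gives a path from $\sigma_0$ to $\bar e\sigma_0$ along which $\tilde\eta-\tilde\xi$ winds once around zero. Teichm\"uller space is simply connected, so the same is true for every path with these ends. This contradicts~\eqref{patheq}.

Thus $G$ is not finitely generated, and neither is $Mod(M,\Sigma)$. We have $d(\Sigma')\ge 3$ by Lemma~\ref{threelem}, so $M$ is hyperbolic. Finally, $d(\Sigma')\le 3$ by Theorem~\ref{mainthm}.
\end{proof}

\end{document}
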